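\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm i}\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\sN}{\mathscr N}\newcommand{\br}[1]{\langle#1\rangle}
\allowdisplaybreaks
\title{The sharp effective stability time\\for the nonlinear Schr\"odinger equation on the circle}
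\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
We determine the effective stability time of the nonlinear Schr\"odinger equation on the circle for almost every convolution potential. The nonlinearity is local and analytic, with leading term a multiple of $|u|^{2\ell}u$, and the data have size $\eps=\ee^{-L}$ in a Gevrey norm of exponent $0<\theta<1$. The logarithm of the stability time is asymptotic to $\frac{2\ell\theta}{1-\theta}L^2/\log L$. Before this time every solution keeps its norm up to a factor $1+o(1)$, and on the same scale some solution grows from $\eps$ to $1/\eps$. Thus Bourgain's time is optimal for the equation itself, and the origin is almost surely unstable. The local equation also attains the Gevrey scales of Yu and Li for every divisor exponent $p>1$. For logarithmic weights we raise the almost sure scale from $L^{2q/(q+1)}$ to $L^{2-1/q}$, and we show that this scale is sharp among analytic, possibly nonlocal, perturbations.
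\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Bourgain's time and the question of its optimality}
When does a small solution of a nonresonant Hamiltonian PDE cease to be small? Normal forms answer half of this question, by giving a time before which nothing can happen. In finite dimension that time is exponential in a power of the inverse perturbation size \cite{N77,P93}. With infinitely many modes the exponents degenerate. For independent random frequencies, Bourgain \cite[(2.14)]{B04} arrived at the time
\begin{equation}\label{eq:bourgain}
 \exp\Big(c\,\frac{L^2}{\log L}\Big),\qquad L=\log(1/\eps).
\end{equation}
Its optimality is discussed as a conjecture in \cite{BCGW24,BG25}.

For NLS with a convolution potential, sub-exponential lower bounds were proved by Faou and Gr\'ebert \cite{FG13} and by Biasco, Massetti and Procesi \cite{BMP20}. Bernier and Gr\'ebert \cite{BG25} reached \eqref{eq:bourgain} for dyadic-block potentials. Bernier, Camps, Gr\'ebert and Wang \cite{BCGW24} reached it for most data of the Schr\"odinger--Poisson equation.

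The closest work is that of Yu and Li \cite[Theorem 1.1]{YL26}. They assume that the divisors of order $m$ below a cutoff $K$ are at least $\gamma^m(CmK)^{-\tau m^p}$. For Gevrey and logarithmic weights they prove stability up to $\exp(c\Phi(L))$, where $\Phi$ is, respectively,
\begin{equation}\label{eq:YL}
 \Phi_{G,p}(L)=\frac{L^{1+1/p}}{(\log L)^{1/p}},\qquad
 \Phi_{U,p,q}(L)=L^{1+(q-1)/(pq+1)}.
\end{equation}
Almost every even convolution potential has $p=1$. They also construct equations in their class for which the norm is multiplied by a prescribed factor $A$ on these scales, along a sequence of data. In those examples the small divisors are implanted, the nonlinearity is nonlocal and depends on $A$, and the origin remains Lyapunov stable.

This leaves open whether NLS itself, with a typical potential, is unstable on the scale \eqref{eq:bourgain}, or at all. The norm-growth constructions of \cite{CKSTT10,G14,BGL26} rely on the quartic resonances of $\mathbb T^2$, which are absent on the circle. The unstable Hamiltonians of \cite{BK05,F23} again have perturbations chosen for the purpose.

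\subsection{Main results}
On $\mathbb T=\mathbb R/2\pi\ZZ$ we consider
\begin{equation}\label{eq:nls}
 \ii u_t=-u_{xx}+V*u+a(|u|^2)u,\qquad
 a(z)=\sum_{l\geq\ell}a_lz^l,\quad a_\ell\neq0,\quad\ell\geq1,
\end{equation}
where $a$ is real analytic near zero and $(V*u)_j=V_ju_j$. The frequencies are $\omega_j=j^2+V_j$. Put $\br j=\max(2,|j|)$ and fix $\rho\geq0$. The random potential is
\begin{equation}\label{eq:law}
 V_j=\br j^{-\rho}v_{[j]},\qquad v_{[j]}\text{ independent and uniform on }[-\tfrac12,\tfrac12].
\end{equation}
The classes are either $[j]=\{j,-j\}$ for all $j$, as in \cite{YL26}, or $[j]=\{j\}$ for all $j$, as in \cite{FG13,BMP20}. Both laws are allowed. For a fixed $s>0$ the norm is
\[
 \|u\|_s^2=\sum_j\ee^{2sf(\br j)}|u_j|^2,
\]
with the Gevrey weight $f(x)=x^\theta$, $0<\theta<1$, or the logarithmic weight $f(x)=[\log(x+\kappa_*)]^q$, $q>1$, $\kappa_*>\ee^q$. We denote the corresponding space by $W_s$. Solutions are mild solutions, continuous in time with values in $W_s$.

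\begin{theorem}[The sharp Gevrey time]\label{thm:main}
Fix a Gevrey weight and a nonlinearity as in \eqref{eq:nls}, and put
\[
 C_*=\frac{2\ell\theta}{1-\theta}.
\]
For almost every $V$ and every $h>0$, the following hold for all sufficiently small $\eps=\ee^{-L}$.
\begin{enumerate}
\item[(i)] Every solution of \eqref{eq:nls} with $\|u(0)\|_s\leq\eps$ exists and satisfies $\|u(t)\|_s\leq(1+h)\|u(0)\|_s$ for
$|t|\leq\exp\big((C_*-h)L^2/\log L\big)$.
\item[(ii)] There is a solution of \eqref{eq:nls} on an interval $[0,T]$ with
\[
 \|u(0)\|_s\leq\eps,\qquad\|u(T)\|_s\geq1/\eps,\qquad
 T\leq\exp\big((C_*+h)L^2/\log L\big).
\]
\end{enumerate}
\end{theorem}

Let $T_A(\eps)$ be the infimum of the positive times at which some solution starting in the $\eps$-ball has norm $A\eps$. Theorem~\ref{thm:main} gives, almost surely and for every $A>1$,
\[
 \lim_{\eps\to0}\frac{\log T_A(\eps)}{L^2/\log L}=\frac{2\ell\theta}{1-\theta}.
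\]
The limit does not depend on $s$, $\rho$ or the sign of the nonlinearity. The same construction realizes the other Gevrey scales in \eqref{eq:YL} with the local equation.

\begin{theorem}[Every divisor exponent]\label{thm:p}
Fix a Gevrey weight, a nonlinearity as in \eqref{eq:nls}, and $p>1$. There are $\gamma,\tau>0$ and a real even $V\in\ell^1(\ZZ)$, with $|V_j|\leq1/8$, such that
\begin{equation}\label{eq:nr}
 \Big|\sum_{j=0}^Kk_j\omega_j\Big|\geq\gamma K^{-\tau m^p}
 \quad\text{for all }K\geq2\text{ and }k\in\ZZ^{K+1}\text{ with }0<\textstyle\sum|k_j|\leq m,
\end{equation}
and such that \eqref{eq:nls} has solutions with $\|u^{(i)}(0)\|_s=\ee^{-L_i}\to0$ that reach the norm $\ee^{L_i}$ before the time $\exp(2\Phi_{G,p}(L_i))$.
\end{theorem}
These frequencies satisfy \cite[Assumption 3.1]{YL26}, so the lower bound $\exp(c\Phi_{G,p}(L))$ of that paper applies to the same equation.

For logarithmic weights the typical time is longer than \eqref{eq:YL} indicates. Put $H_0=\sum_j\omega_j|u_j|^2$. The analytic perturbations in the next statement are those of Definition~\ref{def:class}. They form the class used in \cite{YL26} and include the nonlinearity of \eqref{eq:nls}.

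\begin{theorem}[The typical logarithmic time]\label{thm:log}
Fix a logarithmic weight. There are $c,C>0$ such that the following hold for almost every $V$.
\begin{enumerate}
\item[(i)] For every analytic perturbation $P$, every $h>0$ and all large $L$, the solutions of $H_0+P$ with $\|u(0)\|_s\leq\ee^{-L}$ exist and satisfy $\|u(t)\|_s\leq(1+h)\|u(0)\|_s$ for $|t|\leq\exp(cL^{2-1/q})$.
\item[(ii)] For one analytic perturbation there are solutions with $\|u^{(i)}(0)\|_s=\ee^{-L_i}\to0$ and times $0<T_i\leq\exp(CL_i^{2-1/q})$ such that $\|u^{(i)}(T_i)\|_s/\|u^{(i)}(0)\|_s\to\infty$.
\end{enumerate}
\end{theorem}
The perturbation in (ii) is nonlocal. We do not prove a matching upper bound for the local equation in logarithmic regularity.

\subsection{Comparison and the main steps of the proofs}
The table lists bounds on $\log T$ for NLS with a typical convolution potential.
\begin{center}\small\renewcommand{\arraystretch}{1.3}
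\begin{tabular}{@{}lccc@{}}\toprule
Result & Gevrey, lower & Gevrey, upper & Logarithmic, lower\\\midrule
\cite{BMP20} & $cL^{1+\theta/4}$ & -- & --\\
\cite{YL26} & $cL^2/\log L$ & -- & $cL^{2q/(q+1)}$\\
This paper & $(C_*-o(1))L^2/\log L$ & $(C_*+o(1))L^2/\log L$ & $cL^{2-1/q}$\\\bottomrule
\end{tabular}
\end{center}
We have $2-1/q>2q/(q+1)$ for every $q>1$. At $q=2$ the two exponents are $3/2$ and $4/3$.

The constant $C_*$ comes from a count. About $L^{1/\theta}$ modes can carry an amplitude $\eps^{1+o(1)}$. For $n$ of order $L/\log L$, their combinations of length $n$ give about $L^{n(1/\theta-1)}$ divisors. The nonlinearity shifts the frequencies by $\eps^{2\ell}$, so it can first produce an exact resonance when $n\approx C_*L/\log L$. Such a resonance acts in time $\eps^{-n}$.

For the lower bound we must keep the small divisors from accumulating along the normalization. We weight each monomial exponentially in the length of its harmonic. This imitates the analytic width in the angles in Nekhoroshev theory \cite{P93}. After a preliminary normal form of fixed order, the width can be taken close to $L$.

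For the upper bound we construct many chains of $n$ pump modes that force one higher mode $N$. A second-moment argument finds a chain whose detuning has size $\eps^{2\ell}$, and the action of one pump cancels this detuning. Cancelling a detuning with an action is also the mechanism of \cite{F23,YL26}. Two difficulties arise here because the nonlinearity is prescribed. First, the coupling is a normal-form coefficient of unbounded order, and we need a lower bound for it. We write it as a sum over trees and arrange that suitable variables $v_{[j]}$ each enter a single denominator. Second, the transfer changes the frequencies. We place $N$ so high that its Gevrey weight makes the norm large while its action is still too small to disturb the resonance.

\subsection{Organization of the paper}
Section~\ref{sec:setting} fixes the norms, and Section~\ref{sec:nf} proves the normal form lemma used for both bounds. Section~\ref{sec:lower} proves the lower bounds. Section~\ref{sec:chains} constructs the chains. Section~\ref{sec:gevrey} turns a chain into an unstable solution of \eqref{eq:nls}, and Section~\ref{sec:upper} completes the three upper bounds. Appendix~\ref{app} proves the analytic estimates.

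\section{Setting}\label{sec:setting}
Constants may depend on the weight, $s$, $\rho$, the nonlinearity and a small fixed number $\eta$, but not on $L$. The notation $o(1)$ refers to $L\to\infty$.

\subsection{Fourier coordinates and monomials}
Write $f_j=f(\br j)$. For both weights $\sum_j\ee^{-cf_j}<\infty$ for every $c>0$. By \cite[Lemma B.1]{YL26}, there is $0<C_f<1$ with
\begin{equation}\label{eq:subadd}
 f(x_1+\dots+x_m)\leq f(x_1)+C_f\sum_{i\geq2}f(x_i)\qquad(x_1\geq x_i\geq2).
\end{equation}
We use complex coordinates $u_J$, $J=(j,\sigma)\in\ZZ\times\{\pm1\}$, with $\bar J=(j,-\sigma)$ and $\|u\|_s^2=\frac12\sum_J\ee^{2sf_j}|u_J|^2$. Real points have $u_{(j,+)}=u_j$ and $u_{(j,-)}=\bar u_j$. The actions are $I_j=u_{(j,+)}u_{(j,-)}$, and
\[
 (X_F)_J=-\ii\sigma\,\partial_{u_{\bar J}}F,\qquad \ad_GF=\{F,G\}=dF[X_G].
\]

A \emph{monomial} is a product $u^\cJ=u_{J_1}\cdots u_{J_m}$ with $m\geq3$ and zero momentum, $\sum\sigma_ij_i=0$. Its \emph{charge} is $\sum\sigma_i$. Its \emph{harmonic}, \emph{divisor} and \emph{excess} are
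\[
 k(\cJ)=\sum_i\sigma_ie_{[j_i]},\qquad
 \Omega(\cJ)=\sum_i\sigma_i\omega_{j_i}=k(\cJ)\cdot\omega,\qquad
 \chi(\cJ)=\sum_if_{j_i}-2\max_if_{j_i}.
\]
Here $k$ is an integer vector indexed by the classes, and $|k|$ denotes its $\ell^1$ norm. The excess is the weight used by Bourgain in \cite{B05}. We have $\{H_0,u^\cJ\}=\ii\Omega(\cJ)u^\cJ$. If $|j_1|\geq\dots\geq|j_m|$, zero momentum and \eqref{eq:subadd} give
\begin{equation}\label{eq:excess}
 \frac s4\chi(\cJ)\geq c_*\sum_{i\geq3}f_{j_i},\qquad c_*=\frac{(1-C_f)s}4.
\end{equation}

\subsection{Coefficient norms}
We write $F=\sum_{m\geq3}F_m$, where $F_m=\sum_\cJ F_\cJ u^\cJ$ is a sum over ordered $m$-tuples with symmetric coefficients. The \emph{order} of $F$ is its lowest degree, and $F$ is \emph{real} if $F_{\bar\cJ}=\overline{F_\cJ}$.

\begin{definition}[Analytic perturbations]\label{def:class}
For $0<r\leq1$, $\Lambda\geq1$ and $\mu\geq0$ put
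\[
 |F|_{r,\Lambda,\mu}=\sum_{m\geq3}r^{m-2}\sup_{\deg\cJ=m}\Lambda^{|k(\cJ)|}\ee^{-\mu\chi(\cJ)}|F_\cJ|,
 \qquad |F|_r=|F|_{r,1,0}.
\]
An \emph{analytic perturbation} is a real $P$ with $|P|_r<\infty$ for some $r$.
\end{definition}
Equation \eqref{eq:nls} has Hamiltonian $H_0+P$ with $P=\sum_{l\geq\ell}\frac{a_l}{l+1}\int_{\mathbb T}|u|^{2l+2}\frac{dx}{2\pi}$. This $P$ has zero charge, and $|P|_r\leq Cr^{2\ell}$ for small $r$.

\begin{lemma}[Brackets, evaluation and persistence]\label{lem:calc}
\leavevmode
\begin{enumerate}
\item[(a)] $|\{F_m,G_{m'}\}|_{r,\Lambda,\mu}\leq2mm'|F_m|_{r,\Lambda,\mu}|G_{m'}|_{r,\Lambda,\mu}$.
\item[(b)] There is $C_0\geq1$ with the following property. Let $s/2\leq\varsigma\leq s$, $0\leq\mu\leq\varsigma-s/4$ and $|F|_{r,1,\mu}<\infty$. On the complex ball $\|u\|_\varsigma\leq r/C_0$ the series of $F$ and $X_F$ converge absolutely, they are holomorphic, and
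$\|X_F(u)\|_\varsigma\leq|F|_{r,1,\mu}\|u\|_\varsigma$.
\item[(c)] Let $s_1=(1+C_f)s/2$. A solution of \eqref{eq:nls} in $C([0,T];W_{s_1})$ that stays in a sufficiently small fixed ball and has $u(0)\in W_s$ belongs to $C([0,T];W_s)$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app}.

\section{Normal form lemma}\label{sec:nf}
Let $\sN$ be a set of monomials of degree at most $D$, closed under conjugation. Let $\Pi_\sN$ be the projection of the coefficients onto $\sN$. We remove all of $\sN$ with one generator.

\begin{lemma}[Elimination by a fixed point]\label{lem:nf}
Fix $\Lambda\geq1$ and $0\leq\mu\leq s/4$, and abbreviate $[F]_r=|F|_{r,\Lambda,\mu}$. Suppose that $|\Omega|\geq\delta$ on $\sN$ and that $[P]_r\leq c_0\delta/D^2$, where $c_0$ is a small absolute constant. Then there is $G$ supported on $\sN$ with
\[
 \ee^{\ad_G}(H_0+P)=H_0+Q,\qquad\Pi_\sN Q=0,\qquad
 [G]_r\leq2[P]_r/\delta,\qquad[Q]_{r/2}\leq3[P]_r.
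\]
If $P$ has order at least $m_0$, so does $Q$, and $Q_{m_0}=P_{m_0}-\Pi_\sN P_{m_0}$. Zero charge passes from $P$ to $G$ and $Q$. If $\omega$ depends holomorphically on a parameter and the hypotheses hold uniformly, the coefficients of $Q$ are holomorphic in that parameter.

Suppose moreover that $\omega$ and $P$ are real, and let $s/2<\varsigma\leq s$. Then $G$ and $Q$ are real. On the ball $\|w\|_\varsigma\leq r/(4C_0)$ the time-one map $\cT$ of $X_G$ satisfies
\begin{equation}\label{eq:conj}
 \|\cT^{\pm1}(w)-w\|_\varsigma\leq2[G]_r\|w\|_\varsigma,\qquad
 d\cT(w)X_{H_0+Q}(w)=X_{H_0+P}(\cT(w)),
\end{equation}
and it conjugates the solutions of the two Hamiltonians.
\end{lemma}
\begin{proof}
The unknown is $Y=\{H_0,G\}$, so that $G_\cJ=Y_\cJ/(\ii\Omega(\cJ))$ and
\begin{equation}\label{eq:Q}
 Q=\sum_{l\geq0}\frac{\ad_G^lP}{l!}+\sum_{l\geq0}\frac{\ad_G^lY}{(l+1)!}.
\end{equation}
Let $A=\Pi_{\leq D}\ad_G$ act on polynomials of degree at most $D$. Brackets raise the degree, so $\Pi_\sN Q=0$ is the equation
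\[
 Y=-\Pi_\sN\Big(\ee^A\Pi_{\leq D}P+\sum_{l\geq1}\frac{A^lY}{(l+1)!}\Big).
\]
The operator $A$ is linear in $Y$, and Lemma~\ref{lem:calc}(a) gives $\|A\|\leq2D^2[Y]_r/\delta$. On the ball $[Y]_r\leq2[P]_r$ we therefore have $\|A\|\leq4c_0$. There the right side has norm at most $(1+Cc_0)[P]_r$ and Lipschitz constant at most $Cc_0$. The iteration from $Y=0$ converges, and it preserves order, charge, reality and holomorphic dependence.

The degrees in $\ad_G^lF_m$ lie between $m$ and $m+lD$. Hence
\begin{align*}
 \sum_{l\geq0}\frac{[\ad_G^lF_m]_r}{l!}
 &\leq[F_m]_r\sum_{l\geq0}\frac{(2D[G]_r)^l}{l!}\prod_{i=0}^{l-1}(m+iD)\\
 &=(1-2D^2[G]_r)^{-m/D}[F_m]_r\leq2^{m-2}[F_m]_r.
\end{align*}
Halving the radius gains the factor $2^{2-m}$. Thus \eqref{eq:Q} converges and $[Q]_{r/2}\leq[P]_r+[Y]_r$.

Lemma~\ref{lem:calc}(b) gives the flow and the first estimate in \eqref{eq:conj}, also for $\varsigma=s/2$. The form $H_0$ is continuous on $W_{s/2}$. The holomorphic functions $(H_0+P)\circ\cT$ and $H_0+Q$ have the same Taylor series, so they coincide. Since $\cT$ is symplectic, differentiating this equality gives the second identity in \eqref{eq:conj}. Both of its sides lie in $W_{s/2}$ when $w\in W_\varsigma$. A curve that is continuous in $W_\varsigma$ is a mild solution exactly when it is a $C^1$ solution in $W_{s/2}$. The chain rule in $W_{s/2}$ now gives the conjugacy.
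\end{proof}

\section{Stability time}\label{sec:lower}
\subsection{Counting the divisors}
Conditioning on all variables but one gives
\begin{equation}\label{eq:onediv}
 \PP(|k\cdot\omega|<\delta)\leq2\delta\br j^\rho\qquad\text{if }k_{[j]}\neq0.
\end{equation}
The following standard observation reduces the divisors to a finite set.

\begin{lemma}[Two large indices]\label{lem:large}
Consider a monomial of degree at most $D$ with $|j_1|\geq|j_2|\geq\cdots$. If $K\geq1$, $|j_3|\leq K$ and $|j_1|>3DK^2$, then either $J_2=\bar J_1$ or $|\sum\sigma_ij_i^2|\geq2DK^2$.
\end{lemma}
\begin{proof}
The terms with $i\geq3$ contribute at most $DK^2$. If $\sigma_1=\sigma_2$, use $j_1^2+j_2^2\geq|j_1|$. Otherwise momentum gives $|j_1-j_2|\leq DK$, so $j_1$ and $j_2$ have the same sign. Then $|j_1^2-j_2^2|\geq|j_1|$ unless $j_1=j_2$.
\end{proof}

Fix $\ell\geq1$ and $0<\eta<1/10$. For the Gevrey and the logarithmic weight put, respectively,
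\[
 \beta=\frac{1-\theta}\theta\,\frac{\log L}L,\qquad\beta=2c_*^{-1/q}L^{1/q-1}.
\]
Set $X=2\ell(1-3\eta)L/\beta$, $D_1=\lceil(2\ell+2)/\eta\rceil+1$ and $D_2=L^2$. Define
\begin{align*}
 \sN_1&=\{\deg\cJ\leq D_1,\ k\neq0,\ s\chi/4\leq2D_1L\},\\
 \sN_2&=\{\deg\cJ\leq D_2,\ k\neq0,\ L|k|+s\chi/4\leq X\}.
\end{align*}

\begin{lemma}[Divisors below the threshold]\label{lem:div}
Almost surely, for all large integers $L$,
\[
 |\Omega|\geq\ee^{-\eta L/2}\ \text{ on }\sN_1,\qquad
 |\Omega|\geq\ee^{-2\ell(1-2\eta)L}\ \text{ on }\sN_2.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:excess}, in both sets $|j_3|\leq K$, where $c_*f(K)=X$. According to the weight, $\log K$ is $O(\log L)$ or $O(L^{(2q-1)/q^2})$. In both cases $K=\ee^{o(L)}$. Write $k=k'+k''$, where $k''$ comes from the two largest indices. By Lemma~\ref{lem:large}, $|\Omega|\geq1$ unless $k''$ is supported on indices of modulus at most $3D_2K^2$. This leaves $\ee^{o(L)}$ choices of $k''$.

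In $\sN_1$ there are $\ee^{o(L)}$ choices of $k'$, because $D_1$ is fixed. In $\sN_2$, \eqref{eq:excess} gives $\sum_{[j]}|k'_{[j]}|(L+c_*f_j)\leq X+2L$. Put $x_j=\ee^{-\beta(L+c_*f_j)}\leq1/2$. The number of such $k'$ is at most
\[
 \ee^{\beta(X+2L)}\prod_{[j]}\frac{1+x_j}{1-x_j}\leq\exp\Big(\beta X+2\beta L+4\sum_jx_j\Big).
\]
For the Gevrey weight,
$\sum_jx_j\leq CL^{1-1/\theta}\beta^{-1/\theta}=O(L(\log L)^{-1/\theta})$.
For the logarithmic weight, the inequality $L+c_*f_j\geq L^{1-1/q}(c_*f_j)^{1/q}$ gives $x_j\leq\br j^{-2}$. In both cases the count is at most $\exp(2\ell(1-3\eta)L+o(L))$.

By \eqref{eq:onediv}, the two assertions fail with probability at most $\ee^{-\eta L/2+o(L)}$ and $\ee^{-2\ell\eta L+o(L)}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{The two normalizations and the energy estimate}
\begin{proposition}[Lower bound]\label{prop:lower}
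Let $V$ satisfy Lemma~\ref{lem:div}, and let $P$ be an analytic perturbation of order at least $2\ell+1$. For large integers $L$, every solution with $\|u(0)\|_s\leq\ee^{-L}$ exists for $|t|\leq\ee^{(1-3\eta)X}$ and satisfies $\|u(t)\|_s=(1+o(1))\|u(0)\|_s$ there, uniformly.
\end{proposition}
\begin{proof}
\emph{First normalization.}
Put $r_1=\ee^{-\eta L}$, so that $|P|_{r_1}\leq Cr_1$. Apply Lemma~\ref{lem:nf} to $\sN_1$ with $\Lambda=1$ and $\mu=0$. The generator has norm $o(1)$, and the new perturbation $Q^{(1)}$ has $|Q^{(1)}|_{r_1/2}\leq1$.

\emph{Change of norm.}
Put $r=32C_0\ee^{-L}$ and $\Lambda=\ee^{(1-2\eta)L}$. Three kinds of monomials contribute to $|Q^{(1)}|_{r,\Lambda,s/4}$.
\begin{itemize}
\item Those with $k=0$ have even degree, hence degree at least $2\ell+2$. They contribute at most $(2r/r_1)^{2\ell}$.
\item Those of degree greater than $D_1$ contribute at most $\Lambda^2(2\Lambda r/r_1)^{D_1-1}\leq C\ee^{-2\ell L}$, since $|k|\leq\deg\cJ$ and $2\Lambda r/r_1=C\ee^{-\eta L}$.
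\item The others lie outside $\sN_1$, so $s\chi/4>2D_1L$. They contribute at most $\Lambda^{D_1}\ee^{-2D_1L}\leq\ee^{-2\ell L}$.
\end{itemize}
Therefore $|Q^{(1)}|_{r,\Lambda,s/4}\leq C\ee^{-2\ell(1-\eta)L}$.

\emph{Second normalization.}
This bound is smaller than the divisor bound on $\sN_2$ by a factor $C\ee^{-2\ell\eta L}$. Lemma~\ref{lem:nf} applies again, with a generator of norm $o(1)$. It gives $H_0+Z+R$ with $|Z+R|_{r/2,\Lambda,s/4}\leq1$, where $Z$ collects the monomials with $k=0$. Each monomial of $R$ has degree greater than $L^2$ or satisfies $L|k|+s\chi/4>X$. In the second case $\Lambda^{-|k|}\ee^{-s\chi/4}\leq\ee^{-(1-2\eta)X}$. Hence
\[
 |R|_{r/8,1,s/2}\leq4^{2-L^2}+\ee^{-(1-2\eta)X}\leq2\ee^{-(1-2\eta)X}.
\]

\emph{Energy estimate.}
If $k(\cJ)=0$, then $\sum_i\sigma_i\ee^{2sf_{j_i}}=0$. Thus $H_0+Z$ commutes with $\|w\|_s^2$. By Lemma~\ref{lem:calc}(b),
\[
 \Big|\frac d{dt}\|w\|_s^2\Big|\leq4\ee^{-(1-2\eta)X}\|w\|_s^2\qquad\text{while }\|w\|_s\leq4\ee^{-L}.
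\]
Gronwall's inequality and continuation give the assertion for $w$. By \eqref{eq:conj}, both changes of variables alter the norm by a factor $1+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}(i) and~\ref{thm:log}(i)]
Apply Proposition~\ref{prop:lower} with the integer part of $L$. For the Gevrey weight $X=(1-3\eta)C_*L^2/\log L$, and we let $\eta$ run through a sequence tending to zero. For the logarithmic weight take $\ell=1$; then $X$ is a fixed multiple of $L^{2-1/q}$.
\end{proof}

\section{A common construction of resonant chains}\label{sec:chains}
\subsection{Integer geometry}
Put $\nu=4\ell+1$. Fix integers $n>\nu$ with $n\equiv1\pmod{2\ell}$, $M\geq2$, $g>4nM$ and $B\geq B_0$, where $B_0$ is large and depends only on $\ell$. The pumps have labels $1,\dots,n$, signs $\sigma_i=(-1)^{i+1}$ and momenta $p_i$. For a set $S$ of labels write $p_S=\sum_{i\in S}p_i$ and $\sigma_S=\sum_{i\in S}\sigma_i$. Put $S_m=\{1,\dots,m\}$.

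\begin{lemma}[Completion of a chain]\label{lem:chain}
Let $2M\geq p_{\nu+1}>\dots>p_n>M$ be integers. There are integers $p_1,\dots,p_\nu$ such that, with $N=p_1+g$,
\begin{equation}\label{eq:relations}
 \sum_{i=1}^np_i=N,\qquad\sum_{i=1}^n\sigma_ip_i^2=N^2,
\end{equation}
and the following hold, with constants depending only on $\ell$.
\begin{enumerate}
\item[(a)] $p_1\asymp B^2g$, and $Bg/2\leq|p_i|\leq CBg$ for $2\leq i\leq\nu$. The numbers $|p_1|,\dots,|p_n|,N$ are distinct.
\item[(b)] If $3\leq m\leq n-2\ell$, $S\subset S_{m+2\ell}$, $|S|\leq m$ and $|p_S|=|p_{S_m}|$, then $S=S_m$.
\item[(c)] If $|p_S|=N$, then $S=S_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $2\leq i\leq\nu$, $i\neq3$, put $\alpha_i=\nu+1-i$, and let $\alpha_3$ be minus the sum of these numbers. Since $\sigma_3=1$, we have $\sum\sigma_i\alpha_i^2>0$. Let $p_*=\sum_{i>\nu}p_i<g/2$. For an integer $0\leq x<g$ set
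\[
 p_2=\alpha_2Bg-x,\qquad p_3=\alpha_3Bg+1+x,\qquad p_4=\alpha_4Bg+g-1-p_*,
\]
and $p_i=\alpha_iBg$ for $5\leq i\leq\nu$. Then $\sum_{i\geq2}p_i=g$. The integer $E(x)=\sum_{i\geq2}\sigma_ip_i^2$ has the parity of $g$. Moreover $E(x)=E(0)+2(p_2+p_3)x$, and $p_2+p_3\equiv1\pmod g$. Hence, for one value of $x$,
\[
 p_1=\frac{E(x)-g^2}{2g}=\frac{B^2g}2\sum\sigma_i\alpha_i^2+O(Bg)
\]
is an integer. This gives \eqref{eq:relations}. For large $B$ it also gives (a), with
\[
 N>p_1>-p_3>p_2>p_4>p_5>\dots>p_n>0.
\]

Suppose now that $|p_S|=|p_{S_m}|$ with $3\leq m\leq n$. Since $\sum_{i\geq2}|p_i|=O(Bg)$, we must have $1\in S$ and $p_S=p_{S_m}>0$. The number $p_{S_m}-p_1=g-\sum_{i>m}p_i$ is negative if $m<\nu$ and lies in $(g/2,g]$ otherwise. If $3\notin S$, then $p_S-p_1$ lies in $[0,g/2)\cup[2g,\infty)$. Therefore $3\in S$, and every label missing from $S$ has positive momentum. Taking $m=n$ proves (c).

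In (b), the set $S_{m+2\ell}\setminus S$ has at least $2\ell$ elements. Its momentum is $p_{m+1}+\dots+p_{m+2\ell}$, the sum of the $2\ell$ smallest positive momenta in $S_{m+2\ell}$. It therefore equals $\{m+1,\dots,m+2\ell\}$.
\end{proof}

We call $(p_1,\dots,p_n)$ a \emph{chain}. Its pump modes are $j_i=\sigma_ip_i$, and we put
\[
 \cS=\{j_1,\dots,j_n,N\},\qquad\cP=\prod_iw_{(j_i,\sigma_i)},\qquad\cM=\cP\bar w_N,\qquad
 \partial_*=\sum_i\sigma_i\partial_{I_{j_i}}-\partial_{I_N}.
\]
The monomial $\cM$ has zero charge and zero momentum. Its harmonic $k_*$ has $|k_*|=n+1$. By \eqref{eq:relations}, its divisor is the \emph{detuning}
\begin{equation}\label{eq:y}
 y=k_*\cdot\omega=\sum_i\sigma_iV_{j_i}-V_N.
\end{equation}

\begin{lemma}[Transfer identity]\label{lem:transfer}
Let $F=F(I,\cM,\bar\cM)$ be a real polynomial. The flow of $H_0+F$ conserves each $I_{j_i}+\sigma_iI_N$. Where the pump actions are positive,
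\begin{equation}\label{eq:transfer}
 \ii\frac d{dt}\bar\cM=-(y+\partial_*F)\bar\cM+\partial_\cM F\;|\cP|^2\Big(1-\sum_i\sigma_i\frac{I_N}{I_{j_i}}\Big).
\end{equation}
\end{lemma}
\begin{proof}
Direct calculation gives $\{I_{j_i},\cM\}=\ii\sigma_i\cM$, $\{I_N,\cM\}=-\ii\cM$ and $\ii\{\bar\cM,\cM\}=|\cP|^2-\sum_i\sigma_i|\cM|^2/I_{j_i}$. Apply the Leibniz rule.
\end{proof}

\subsection{A chain with prescribed detuning}
Put $d=n-\nu$, fix an integer $R\geq1$, and suppose that $b=\lfloor M/(Rd)\rfloor\geq16$. Take $Rd$ disjoint intervals of $b$ integers in $(M,2M]$ and divide them into $R$ groups of $d$ intervals. Choose a group, choose one integer in each of its intervals, and complete these integers by Lemma~\ref{lem:chain}. This defines a family $\mathscr F$ of $Rb^d$ chains.

\begin{lemma}[Existence of a near resonance]\label{lem:exist}
There are $c,d_0>0$, depending only on $\ell$ and $\rho$, with the following property. Let $d\geq d_0$, and let $\cI\subset[-M^{-\rho},M^{-\rho}]$ be an interval with $b^d|\cI|\geq\sqrt d$. With probability at least $1-\ee^{-cR}$, some chain of $\mathscr F$ has $y\in\cI$.
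\end{lemma}
\begin{proof}
Condition on the $V_j$ with $|j|>2M$. The $R$ groups then become independent, so it suffices to show that each succeeds with probability at least $c$.

Put $\Sigma=\sqrt d\,M^{-\rho}$. Consider a signed sum of at least $d/2$ independent variables $V_j$ with $M<|j|\leq2M$. Its density is even and unimodal, as a convolution of centred uniform densities. It is at most $C/\Sigma$, by Fourier inversion, H\"older's inequality and $\int|t^{-1}\sin t|^m\,dt\leq C/\sqrt m$. A sum of $d$ such terms has variance at most $\Sigma^2/12$, so it lies in $[-\Sigma,\Sigma]$ with probability at least $1/2$. These three facts show that its density is at least $c/\Sigma$ on $[-c\Sigma,c\Sigma]$.

The conditioned terms in \eqref{eq:y} sum to at most $(\nu+1)M^{-\rho}$ in modulus. Put $\varpi=|\cI|/\Sigma$. For large $d$, each chain therefore has $c\varpi\leq\PP(y\in\cI)\leq C\varpi$.

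Consider two distinct chains of one group, and condition on the variables of the first. If they differ in at least $d/2$ intervals, both succeed with probability at most $C\varpi^2$. In every case this probability is at most $C\sqrt d\,\varpi^2$. At most $2^db^{3d/2}\leq b^{2d}/\sqrt d$ ordered pairs differ in fewer than $d/2$ intervals. Since $b^d\varpi\geq1$, the number $Z$ of successful chains in the group satisfies
\[
 \mathbb EZ\geq cb^d\varpi,\qquad\mathbb EZ^2\leq C(b^d\varpi)^2.
\]
Thus $\PP(Z>0)\geq(\mathbb EZ)^2/\mathbb EZ^2\geq c$.
\end{proof}

\section{The Gevrey case: coupling and amplification time}\label{sec:gevrey}
In this section $f(x)=x^\theta$ and $P$ is the perturbation of \eqref{eq:nls}. Fix $0<\eta\leq1/100$ and $c_1,C_1>0$. Let $L$ be large, $\eps=\ee^{-L}$ and $L^{c_1}\leq n\leq C_1L/\log L$. We use chains with
\begin{equation}\label{eq:param}
 M=\lfloor(L/\log L)^{1/\theta}\rfloor,\qquad B=\lceil(\log L)^{2/\theta}\rceil,\qquad
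 g=\lceil(nL\log L)^{1/\theta}B^{-2}\rceil,
\end{equation}
and the normalization degree $D=\lceil n\log^2L\rceil$. Then $g>4nM$, because $\theta<1$. Put $\Gamma=s(N^\theta-p_1^\theta)$. Lemma~\ref{lem:chain}(a) gives
\begin{equation}\label{eq:sizes}
 N^\theta\asymp nL\log L,\qquad\sum_{i\geq2}|p_i|^\theta=O\Big(\frac{nL}{\log L}\Big),\qquad
 \Gamma\asymp\frac{nL\log L}{B^2}.
\end{equation}
In particular $N\leq L^C$, $\Gamma=o(nL)$ and $\Gamma/L\to\infty$. All estimates below are uniform in the chain.

\subsection{Admissible chains}
A factor of a monomial is \emph{outer} if its index is not in $\cS$. Let $\sN$ consist of the monomials of degree at most $D$ that have at most two outer factors and satisfy $k\notin\ZZ k_*$.

We treat the detuning as a parameter. Let $\omega(y)$ be obtained from $\omega$ by replacing the frequency of the class $[N]$ with $\sum\sigma_i\omega_{j_i}-y$. This family does not depend on $v_{[N]}$, and it equals $\omega$ at the true detuning. We have
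\begin{equation}\label{eq:elim}
 k\cdot\omega(y)=(k+k_{[N]}k_*)\cdot\omega-k_{[N]}y.
\end{equation}

For sets of labels with $\sigma_S=\pm1$ we define tree sums. Put $\cA_{\{i\}}=1$. For $|S|\geq3$ put
\begin{equation}\label{eq:tree}
 \cB_S=\sum_{l\geq\ell}a_l\,l!\,(l+1)!\sum_\pi\prod_{S'\in\pi}\cA_{S'},\qquad
 \Delta_S=\sigma_S\sum_{i\in S}\sigma_i\omega_{j_i}-\omega_{\sigma_Sp_S},
\end{equation}
and $\cA_S=\cB_S/\Delta_S$ if $S\neq S_n$. Here $\pi$ runs over the unordered partitions of $S$ into $2l+1$ sets of charge $\pm1$. Almost surely no denominator vanishes. By Lemma~\ref{lem:chain}(c), none of them depends on $v_{[N]}$.

\begin{definition}[Admissibility]
The chain is \emph{admissible} if
\begin{equation}\label{eq:adm}
 |k(\cJ)\cdot\omega(0)|\geq2\eps^{2\eta}\ \text{ for all }\cJ\in\sN,\qquad|\cB_{S_n}|\geq\eps^{2\eta n}.
\end{equation}
This event is independent of $v_{[N]}$.
\end{definition}

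\begin{lemma}[Divisors and noncancellation]\label{lem:adm}
A given chain fails to be admissible with probability at most $\eps^{2\eta-o(1)}$.
\end{lemma}
\begin{proof}
We have $|\omega_j(0)-j^2|\leq n$. By Lemma~\ref{lem:large} with $K=N$, the first condition needs to be checked only for harmonics supported on $|j|\leq3DN^2$. Their number is at most
\[
 (CDN^2)^2\,2^{n+1}\binom{D+n+1}{n+1}=\exp O(n\log\log L)=\eps^{-o(1)}.
\]
For each of them $k+k_{[N]}k_*\neq0$. Equations \eqref{eq:onediv} and \eqref{eq:elim} give the required bound.

For the second condition let $m\equiv1\pmod{2\ell}$ and $2\ell+1\leq m\leq n-2\ell$. The sum $\cB_{S_{m+2\ell}}$ is a polynomial in the $1/\Delta_S$ with $S\subset S_{m+2\ell}$ and $|S|\leq m$. The set $S_m$ occurs only through the partition into $S_m$ and $2\ell$ singletons. Apply Lemma~\ref{lem:chain}(b) to these sets and to the singletons. It shows that the variable $v=v_{[p_{S_m}]}$ enters $\Delta_{S_m}$ and none of the other denominators. Therefore
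\[
 \cB_{S_{m+2\ell}}=\cB'+a_\ell\,\ell!\,(\ell+1)!\,\frac{\cB_{S_m}}{\Delta_{S_m}},
\]
where $\cB'$ and $\cB_{S_m}$ do not depend on $v$.

Given the other variables, $\Delta_{S_m}$ has density at most $N^\rho$ and modulus at most $L^C$. Its reciprocal thus has density at most $L^{C'}$. Consequently
\[
 \PP\big(|\cB_{S_{m+2\ell}}|<\eps^{2\eta}|\cB_{S_m}|\big)\leq CL^{C'}\eps^{2\eta}.
\]
There are fewer than $n/2$ values of $m$, and $\cB_{S_{2\ell+1}}=a_\ell\,\ell!\,(\ell+1)!$. Outside the union of these events, $|\cB_{S_n}|\geq c\eps^{\eta n}\geq\eps^{2\eta n}$.
\end{proof}

\subsection{The partial normal form}
From now on the chain is admissible, and the argument is deterministic. As in KAM theory \cite{KP96}, we normalize only the terms that are at most quadratic in the outer variables.

For complex $|y|\leq\eps^{3\eta}$, the divisors on $\sN$ have modulus at least $\eps^{2\eta}$, by \eqref{eq:elim}. Lemma~\ref{lem:nf} applies with $r_0=\eps^{2\eta}$, $\Lambda=1$ and $\mu=0$. It gives
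\begin{equation}\label{eq:GQ}
 |G|_{r_0}\leq C\eps^{2\eta},\qquad|Q|_{r_0/2}\leq Cr_0^{2\ell}.
\end{equation}

\begin{lemma}[The retained terms]\label{lem:structure}
We have
\begin{equation}\label{eq:structure}
 Q=F+\sum_{j\notin\cS}I_jF^{(j)}+Q_{\rm out}+Q_{>D}.
\end{equation}
Here $F$ and $F^{(j)}$ are polynomials in $(I_{j'})_{j'\in\cS}$, $\cM$ and $\bar\cM$. The monomials of $Q_{\rm out}$ have at least three outer factors, and $Q_{>D}$ has order greater than $D$.
\end{lemma}
\begin{proof}
Take a monomial with at most two outer factors and harmonic $lk_*$. Let $h_j$ be its number of factors $(j,+)$ minus its number of factors $(j,-)$, minus $l$ times the same difference for $\cM$. Then $\sum_jjh_j=0$, and $h$ sums to zero on each class. We must show that $h=0$. This is immediate when the classes are singletons.

For the even law, $h_{-j}=-h_j$. At least one of $\pm j$ is outer, so $\sum_{j>0}|h_j|\leq2$. Together with $\sum_{j>0}jh_j=0$, this forces $h=0$.
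\end{proof}

We write $F=F(I,\cM,\bar\cM;y)$, expressing $\cM\bar\cM$ through the actions. Put $r_1=\eps^{3\eta}$. By \eqref{eq:GQ}, on the polydisc $|w_J|\leq r_1$ the moduli of the terms of degree $m$ in $F$ sum to at most
\begin{equation}\label{eq:Fm}
 Cr_0^{2\ell+2}(8nr_1/r_0)^m.
\end{equation}
Regarding the arguments of $F$ as independent complex variables, we obtain
\begin{equation}\label{eq:Fbound}
 |F|\leq1\qquad\text{for }|I_j|\leq r_1^2,\quad|\cM|,|\bar\cM|\leq r_1^{n+1}.
\end{equation}

\subsection{Cancellation of the detuning and size of the coupling}
The initial actions will be $I=\xi\zeta$, where $\xi$ is a scalar and
\[
 \zeta_{j_i}=\ee^{-2s|p_i|^\theta}\quad(i<n),\qquad\zeta_{j_n}=1,\qquad\zeta_N=0.
\]
The lowest part of $F(I,0,0;y)$ is the average of $P_{2\ell+2}$ over the angles, namely
\[
 \frac{a_\ell}{\ell+1}\sum_{|\alpha|=\ell+1}\binom{\ell+1}\alpha^2I^\alpha.
\]
Suppose that $I_{j_n}=1$ and that the other actions vanish. The derivative of this polynomial is then $a_\ell$ in the direction $I_{j_n}$ and $(\ell+1)a_\ell$ in every other direction. The coefficients of $\partial_*$ sum to zero and $\sigma_n=1$, so its $\partial_*$ derivative is $-\ell a_\ell$. At $I=\zeta$ this value changes by $O(n^2\ee^{-2sM^\theta})=o(1)$.

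The other terms of $F(I,0,0;y)$ have degree at least $2\ell+4$ in $w$. By \eqref{eq:Fm} and Cauchy's estimate, their $\partial_*$ derivative at $\xi\zeta$ is $O(n^{2\ell+5}\eps^{2\eta}r_1^{2\ell})$ for $|\xi|\leq r_1^2/2$. The Schwarz lemma now gives, uniformly for $|\xi|\leq\eps^{7\eta}$ and $|y|\leq\eps^{3\eta}$,
\[
 -\partial_*F(\xi\zeta,0,0;y)=\xi^\ell(\ell a_\ell+o(1)).
\]
As a function of $y$, this maps the disc of radius $\eps^{3\eta}$ holomorphically into the disc of radius $C\eps^{7\eta}$. It has a unique fixed point $\mathsf y(\xi)$, which is holomorphic in $\xi$ and real for real $\xi$. Thus
\begin{equation}\label{eq:tuned}
 \mathsf y(\xi)+\partial_*F(\xi\zeta,0,0;\mathsf y(\xi))=0,\qquad\mathsf y(\xi)=\xi^\ell(\ell a_\ell+o(1)).
\end{equation}
The \emph{coupling} is the holomorphic function
\[
 \mathsf c(\xi)=\partial_\cM F(\xi\zeta,0,0;\mathsf y(\xi)).
\]
By \eqref{eq:Fbound}, $|\mathsf c(\xi)|\leq\eps^{-4\eta n}$ for $|\xi|\leq\eps^{7\eta}$.

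\begin{lemma}[The coupling at zero amplitude]\label{lem:c0}
We have $\mathsf c(0)=\cB_{S_n}$.
\end{lemma}
\begin{proof}
Take $y=0$. Evaluate the second identity of \eqref{eq:conj} at the complex point whose only nonzero coordinates are $w_{(j_i,\sigma_i)}=x_i$. We compare the coefficients of $x^S=\prod_{i\in S}x_i$. Since $P$, $G$ and $Q$ have zero charge and zero momentum, $x^S$ occurs only if $\sigma_S=\pm1$, and only in the component $J_S=(\sigma_Sp_S,\sigma_S)$. Let $\cT_S$ be its coefficient in $\cT$, so that $\cT_{\{i\}}=1$.

The coefficient of $x^S$ in $X_Q$ comes from the monomial $x^Sw_{\bar J_S}$, which has at most one outer factor. If $3\leq|S|<n$, its harmonic satisfies $0<|k|<n+1$. The monomial then lies in $\sN$, and its coefficient in $Q$ vanishes. If $S=S_n$, the monomial is $\cM$, with coefficient $\mathsf c(0)$. On the left side of the identity, the coefficient of $x^S$ is therefore
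\[
 -\ii\Big(\sum_{i\in S}\sigma_i\omega_{j_i}\Big)\cT_S-\ii\,\mathsf c(0)\mathbf 1_{S=S_n}.
\]
The components of $X_P$ with sign $\sigma$ are the Fourier coefficients of $-\ii\sigma\sum_la_l(u^\sigma)^{l+1}(u^{-\sigma})^l$, where $u^\sigma=\sum_ju_{(j,\sigma)}\ee^{\ii\sigma jx}$. On the right side, the coefficient is thus
\[
 -\ii\sigma_S\Big(\omega_{\sigma_Sp_S}(0)\,\cT_S+\sum_la_l\,l!\,(l+1)!\sum_\pi\prod_{S'\in\pi}\cT_{S'}\Big).
\]
Comparison with \eqref{eq:tree} and induction on $|S|$ give $\cT_S=\cA_S$ for $S\neq S_n$. For $S=S_n$ the terms containing $\cT_S$ cancel, because $y=0$. What remains is the assertion.
\end{proof}

Let $\cI_L$ be the interval with endpoints $2\ell a_\ell\eps^{2\ell}$ and $3\ell a_\ell\eps^{2\ell}$. We call a value $y\in\cI_L$ \emph{good} if there is $\xi$ with
\begin{equation}\label{eq:good}
 \eps^2\leq\xi\leq4\eps^2,\qquad\mathsf y(\xi)=y,\qquad|\mathsf c(\xi)|\geq\eps^{30\eta n}.
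\end{equation}
The set of good values does not depend on $v_{[N]}$.

\begin{lemma}[Most detunings are good]\label{lem:good}
The values in $\cI_L$ that are not good have measure at most $\eps^{1/2}|\cI_L|$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:c0} and \eqref{eq:adm}, $|\mathsf c(0)|\geq\eps^{2\eta n}$. Jensen's formula on $|\xi|\leq\eps^{7\eta}$ shows that $\mathsf c$ has at most $6\eta n/(1-7\eta)\leq7\eta n$ zeros in $|\xi|<\eps$.

Divide $\mathsf c$ by the Blaschke product of these zeros for the disc $|\xi|<\eps$, and call the quotient $\tilde{\mathsf c}$. The function $\log(\eps^{-4\eta n}/|\tilde{\mathsf c}|)$ is harmonic and nonnegative, and it is at most $6\eta nL$ at the origin. Harnack's inequality gives $|\tilde{\mathsf c}|\geq\eps^{8\eta n}$ on $|\xi|\leq4\eps^2$. At distance at least $\eps^3$ from its zero, a Blaschke factor has modulus at least $\eps^3$. Hence $|\mathsf c|\geq\eps^{29\eta n}$ on $[\eps^2,4\eps^2]$, outside a set of measure at most $n\eps^3$.

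By \eqref{eq:tuned}, the image $\mathsf y([\eps^2,4\eps^2])$ contains $\cI_L$. Cauchy's estimate gives $|\mathsf y'|\leq C\eps^{2\ell-2}$ on $[\eps^2,4\eps^2]$. The image of the exceptional set thus has measure at most $Cn\eps^{2\ell+1}$.
\end{proof}

\subsection{The amplification time}
\begin{proposition}[Growth along a good chain]\label{prop:growth}
Suppose that the chain is admissible and that its detuning is good. Then \eqref{eq:nls} has a solution in $C([0,T];W_s)$ with
\[
 \|u(0)\|_s=\eps^{1+o(1)},\qquad\|u(T)\|_s\geq\eps^{-2},\qquad T\leq\exp\big((1+31\eta)nL\big).
\]
\end{proposition}
\begin{proof}
\emph{Data and scales.}
Take $\xi$ from \eqref{eq:good} and write $\mathsf c=\mathsf c(\xi)$. Put $w_{j_i}(0)=(\xi\zeta_{j_i})^{1/2}$, and let all other modes vanish. Then
\[
 \|w(0)\|_s^2=\xi\big(n-1+\ee^{2sp_n^\theta}\big)=\eps^{2+o(1)}.
\]
Define
\[
 \cP_0=|\cP(0)|,\qquad\lambda=\ee^{-sN^\theta+\Gamma/2},\qquad T_*=\frac{2\lambda}{|\mathsf c|\cP_0},\qquad\mathfrak e=\eps^{D/4}.
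\]
The number $\lambda$ is the target amplitude of the mode $N$. By \eqref{eq:sizes} and the two bounds on $\mathsf c$,
\begin{equation}\label{eq:T}
 \lambda/\cP_0=\ee^{(1+o(1))nL},\qquad1\leq T_*\leq\ee^{(1+31\eta)nL}.
\end{equation}
Three scales are separated: $\log T_*\asymp nL$, $\log(1/\lambda)\asymp nL\log L$ and $\log(1/\mathfrak e)\asymp nL\log^2L$.

Define $s'=s-o(1)$ by $\lambda\ee^{s'N^\theta}=\eps$. We solve the equation of $H_0+Q$ in $W_{s'}$ and denote the outer part of $w$ by $z$. Let $T\leq T_*$ be maximal such that, on $[0,T]$,
\begin{equation}\label{eq:boot}
 \|w\|_{s'}\leq\eps^{1-\eta},\qquad\|z\|_{s'}\leq\mathfrak e,\qquad|w_N|\leq\lambda.
\end{equation}

\emph{Outer modes.}
Lemma~\ref{lem:calc}(b) and \eqref{eq:GQ} give
$\|X_{Q_{>D}}\|_{s'}\leq(2C_0\eps^{1-3\eta})^{D-1}\leq\mathfrak e^2$.
The field of $Q_{\rm out}$ vanishes to second order in $z$. So do the components in $\cS$ of the field of $\sum I_jF^{(j)}$. Both are bounded by one on the complex ball of radius $r_0/(2C_0)$, so the Schwarz lemma bounds them by $C\mathfrak e^2/r_0^2$. The total of these errors is at most $\mathfrak e^{3/2}$.

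The first two terms of \eqref{eq:structure} conserve every outer action. Therefore $\|z\|_{s'}\leq T_*\mathfrak e^{3/2}<\mathfrak e/2$. The modes in $\cS$ obey the equations of $H_0+F$, up to an error $\mathfrak e$.

\emph{Pumps.}
Lemma~\ref{lem:transfer} gives
\begin{equation}\label{eq:pumps}
 |I_{j_i}-\xi\zeta_{j_i}|\leq\lambda^2+CT_*\mathfrak e\leq2\lambda^2,\qquad
 \frac{\lambda^2}{\xi\zeta_{j_i}}\leq\ee^{-\Gamma+2L}=o(1/n).
\end{equation}
Hence $|\cP|=(1+o(1))\cP_0$, and the last bracket in \eqref{eq:transfer} is $1+o(1)$. Moreover $\|w\|_{s'}^2\leq2\|w(0)\|_s^2+\eps^2+\mathfrak e^2$. The first two inequalities of \eqref{eq:boot} are thus strict. It follows that $T=T_*$ or $|w_N(T)|=\lambda$.

\emph{The forced mode.}
By \eqref{eq:T}, $|\cM|\leq2\cP_0\lambda\leq\lambda^2$. On half of the polydisc in \eqref{eq:Fbound}, the second derivatives of $F$ are $\ee^{O(nL)}$. Equations \eqref{eq:tuned} and \eqref{eq:pumps} give
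\[
 |y+\partial_*F|+|\partial_\cM F-\mathsf c|\leq\ee^{O(nL)}\lambda^2.
\]
By the separation of scales, the right side is both $o(|\mathsf c|)$ and $o(1/T_*)$. The first term of \eqref{eq:transfer} is therefore $o(\cP_0\lambda/T_*)=o(|\mathsf c|\cP_0^2)$. The same is true of the error $O(n\mathfrak e)$ caused by the other terms of $Q$. We obtain
\[
 \ii\frac d{dt}\bar\cM=(1+o(1))\,\mathsf c\,\cP_0^2,\qquad
 |w_N(t)|=\frac{|\cM|}{|\cP|}=(1+o(1))\frac{2\lambda t}{T_*}.
\]
This excludes $T=T_*$, so $|w_N(T)|=\lambda$.

\emph{Return to the original variables.}
The function $u=\cT(w)$ solves \eqref{eq:nls} and is small in $W_{s'}$. By \eqref{eq:conj}, $\|u(0)\|_s=(1+o(1))\|w(0)\|_s$. Since $s'>s_1$, Lemma~\ref{lem:calc}(c) gives $u\in C([0,T];W_s)$. Equations \eqref{eq:conj} and \eqref{eq:GQ} also give $\|u-w\|_{s'}\leq C\eps^{1+\eta}$. By the definition of $s'$, this implies $|u_N(T)|\geq\lambda/2$. Hence $\|u(T)\|_s\geq\frac12\ee^{\Gamma/2}\geq\eps^{-2}$.
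\end{proof}

\section{Upper bounds and sharp stability scales}\label{sec:upper}
\subsection{Typical potentials in Gevrey regularity}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
For a large integer $L$, choose $n\equiv1\pmod{2\ell}$ with
\[
 n=(2\ell+\eta)\frac\theta{1-\theta}\frac L{\log L}+O(1).
\]
Use the parameters \eqref{eq:param} and $R=\lceil\log^2L\rceil$. Then $b=L^{1/\theta-1+o(1)}$, so both $b^d$ and $|\mathscr F|$ equal $\eps^{-2\ell-\eta+o(1)}$. By Lemma~\ref{lem:exist}, some chain has $y\in\cI_L$, except with probability $\ee^{-c\log^2L}$.

Fix a chain and condition on all variables except $v_{[N]}$. This determines its admissibility and its good values, while $y$ has density at most $N^\rho$. We say that the chain fails if $y\in\cI_L$ but the hypotheses of Proposition~\ref{prop:growth} do not hold. By Lemmas~\ref{lem:adm} and~\ref{lem:good}, the probability of failure is at most
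\[
 N^\rho|\cI_L|\big(\eps^{2\eta-o(1)}+\eps^{1/2}\big)=\eps^{2\ell+2\eta-o(1)}.
\]
The probability that some chain of $\mathscr F$ fails is thus at most $\eps^{\eta-o(1)}$.

Both exceptional probabilities are summable in $L$. Almost surely, Proposition~\ref{prop:growth} therefore applies for every large integer $L$. Given a small size $\ee^{-L'}$, apply it with $L=\lceil(1+\eta)L'\rceil$. The solution starts below $\ee^{-L'}$ and exceeds $\ee^{L'}$ at a time $T$ with $\log T\leq(C_*+O(\eta))L'^2/\log L'$. Finally, let $\eta$ run through a sequence tending to zero.
\end{proof}

\subsection{Prescribed divisor exponents}
Here we implant the detunings, following the idea of \cite[Lemma 8.1]{YL26}.

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Take the even classes, $\rho=2$ and $\eta=1/100$. For a rapidly increasing sequence $L_i$, choose one chain with $n_i=(L_i/\log L_i)^{1/p}+O(1)$ and the parameters \eqref{eq:param}. Arrange that $M_{i+1}>3D_iN_i^2$.

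Call a class \emph{free} if it is none of the $[N_i]$, and give the free classes the law \eqref{eq:law}. Independently, let each $y_i$ be uniform on $\cI_{L_i}$, and define $V_{\pm N_i}$ by \eqref{eq:y}. Then $|V_{N_i}|\leq|y_i|+n_iM_i^{-2}$. For a sufficiently large and sparse sequence, $V\in\ell^1$ and $|V_j|\leq1/8$.

Let $k$ be as in \eqref{eq:nr}, and let $k_*^{(i)}$ be the harmonic of the $i$th chain. Write
\[
 k\cdot\omega=k'\cdot\omega-\sum_ik_{[N_i]}y_i,\qquad k'=k+\sum_ik_{[N_i]}k_*^{(i)}.
\]
The vector $k'$ is supported on free classes with $|j|\leq K$. If $k'\neq0$, the density of $k\cdot\omega$ is at most $K^2$. If $k'=0$, some $i$ has $k_{[N_i]}\neq0$, $m>n_i$ and $K\geq N_i$. The density is then at most $|\cI_{L_i}|^{-1}\leq K^{Cm^p}$, because $n_i^p\log N_i\geq cL_i$. There are at most $(4K)^m$ vectors $k$ for given $K$ and $m$. For large $\tau$, a union bound shows that \eqref{eq:nr} fails with probability $O(\gamma)$. Thus it holds almost surely for some $\gamma>0$.

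The proof of Lemma~\ref{lem:adm} remains valid for this law. Indeed, the nonzero vectors $k+k_{[N]}k_*$ used there do not meet the later chains, and they have at most two nonzero entries on the earlier ones. They stay nonzero after the earlier classes $[N_i]$ are eliminated. The variables $v_{[p_{S_m}]}$ are free and are not pump variables of any chain.

Each $y_i$ is independent of the frequencies outside $[N_i]$. By Lemmas~\ref{lem:adm} and~\ref{lem:good} and the Borel--Cantelli lemma, Proposition~\ref{prop:growth} almost surely applies for all large $i$. Since $n_iL_i\sim\Phi_{G,p}(L_i)$, the theorem follows after replacing $L_i$ by $\log(1/\|u^{(i)}(0)\|_s)\sim L_i$.
\end{proof}

\subsection{The logarithmic example}
We cancel the detuning with a quartic action term, as in \cite{F23,YL26}.

\begin{proof}[Proof of Theorem~\ref{thm:log}(ii)]
Use Section~\ref{sec:chains} with $\ell=1$, $B=B_0$, $R=\lceil\log^2L\rceil$ and
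\[
 M=\lceil\exp(L^{1/q})\rceil,\qquad n=(2s+3)L^{1-1/q}+O(1),\qquad g=5nM.
\]
Put $\xi=\ee^{-2(1+s)L}$. Then $b^d\xi=\ee^{(1+o(1))L}$. By Lemma~\ref{lem:exist}, almost surely every large integer $L$ has a chain with $0\leq y\leq\xi$. Since $N\asymp nM$ and $N/p_1\geq1+c$,
\[
 f(p_1)=(1+o(1))L,\qquad f(N)-f(p_1)\geq cL^{1-1/q}.
\]
Choose a sequence of such chains for which the sets $\cS\cup\{M\}$ are disjoint. Let $P$ be the sum of $I_MI_N+\cM+\bar\cM$ over the sequence. Its coefficients are bounded, so it is an analytic perturbation. The modes in each set $\cS\cup\{M\}$ span an invariant subspace.

On one of these subspaces take $I_{j_i}(0)=\xi$, $I_M(0)=y$ and $u_N(0)=0$. Then
\[
 \xi\ee^{2sf(p_1)}\leq\|u(0)\|_s^2\leq(n+1)\xi\ee^{2sf(p_1)},
\]
so $\|u(0)\|_s=\ee^{-(1+o(1))L}$. The action $I_M$ is conserved, and $y+\partial_*P=y-I_M=0$. While $I_N\leq\xi/n^2$, Lemma~\ref{lem:transfer} gives $|\cP|=(1+o(1))\xi^{n/2}$ and $|u_N(t)|=(1+o(1))\xi^{n/2}t$. Hence $I_N$ reaches $\xi/n^2$ before the time $\xi^{-n/2}=\exp O(L^{2-1/q})$. At that moment the norm has grown by a factor at least $(n+1)^{-3/2}\ee^{s(f(N)-f(p_1))}$, which tends to infinity.
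\end{proof}

\appendix
\section{Analytic estimates}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:calc}]
(a) We add the two weights to the contraction argument of \cite[Appendix C]{YL26}. The coefficient of $\cJ$ in $\{F_m,G_{m'}\}$ is an average over the ways of splitting $\cJ$ into $m-1$ and $m'-1$ factors. For each splitting, momentum determines the contracted index $j$ from its sign. This gives two terms of modulus $mm'|F_{\cJ'}||G_{\cJ''}|$.

The contracted factors cancel in the harmonic, so $|k(\cJ)|\leq|k(\cJ')|+|k(\cJ'')|$. Let $\phi,\phi',\phi''$ be the largest values of $f_{j_i}$ in $\cJ,\cJ',\cJ''$. Then $f_j\leq\min(\phi',\phi'')$ and $\phi\leq\max(\phi',\phi'')$. Hence
\[
 \chi(\cJ)-\chi(\cJ')-\chi(\cJ'')=2(\phi'+\phi''-f_j-\phi)\geq0.
\]
The weight $\Lambda^{|k|}\ee^{-\mu\chi}$ is thus submultiplicative, which proves (a).

(b) Pair the weighted components of $X_{F_m}(u)$ with a unit vector of $\ell^2$. The output weight divided by the product of the input weights is at most $\ee^{-\varsigma\chi}$. By \eqref{eq:excess},
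\[
 \ee^{-\varsigma\chi}\leq\ee^{-\mu\chi}\prod_{i\geq3}\ee^{-c_*f_{j_i}}.
\]
There are at most $m^2$ positions for the two largest indices. Sum over these two by Cauchy--Schwarz, using momentum. Sum over each remaining index by Cauchy--Schwarz against $(\ee^{-c_*f_j})\in\ell^2$. This gives
\[
 \|X_{F_m}(u)\|_\varsigma\leq C^m\sup_\cJ\big(\ee^{-\mu\chi}|F_\cJ|\big)\|u\|_\varsigma^{m-1},
\]
also when every term is replaced by its modulus. The same computation bounds $F_m(u)$. Take $C_0=2C^3$ and sum over $m$.

(c) By \eqref{eq:subadd}, the output weight is at most $\ee^{sf_j}$ for the largest input times $\ee^{C_fsf_j}$ for each other input. Since $s_1>C_fs$, Young's inequality bounds the multilinear form of $X_{P_m}$ in $W_s$ by
\[
 C^m\sum_i\|u^{(i)}\|_s\prod_{i'\neq i}\|u^{(i')}\|_{s_1}.
\]
On a small ball of $W_{s_1}$, the field $X_P$ therefore satisfies $\|X_P(u)\|_s\leq\|u\|_s$ and is Lipschitz on bounded subsets of $W_s$. Local existence in $W_s$, Gronwall's inequality and uniqueness in $W_{s_1}$ give (c).
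\end{proof}

\end{document}
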